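\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\arabic*.}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{step}{Step}

\renewcommand{\O}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fW}{\mathfrak W}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
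\newcommand{\spc}{\operatorname{sp}}
\newcommand{\hotimes}{\mathbin{\hat\otimes}}
\newcommand{\iv}{[\tfrac1\varpi]}

\title{Noetherian approximation for proper families of adic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a smooth proper morphism $X\to S$ to an arbitrary analytic adic space, for example to a perfectoid space, we show that $X$ is locally on $S$ the pullback of a smooth proper morphism of Noetherian adic spaces. If $S$ lies over $\Q_p$, these can be taken to be rigid spaces over $\Q_p$. The analogous result holds for flat families with singular fibres. This extends the spreading-out theorem of Conrad--Gabber from points to all bases.

Second, we show that countably many families over $\Z((t))$ suffice for all bases and all characteristics at once, and that these families are everywhere versal.
\end{abstract}
\maketitle

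\section{Introduction}
A proper morphism of finite presentation to an affine scheme is always defined over a finitely generated ring \cite[IV, \S8]{EGA}, and much of algebraic geometry over general bases rests on this fact. In non-archimedean geometry, non-Noetherian bases have become unavoidable since the introduction of perfectoid spaces \cite{Sch12}, whereas the basic theorems on proper morphisms were proved for rigid spaces. One would therefore like to have the same principle here.

Let $f:X\to S$ be a smooth proper morphism of adic spaces over a non-archimedean field $K$. \emph{Is $f$, locally on $S$, the pullback of a smooth proper morphism of rigid spaces?} The algebraic argument does not apply. The space $X$ is glued along convergent power series, which have infinitely many coefficients in $\O(S)$, and truncating these series destroys the cocycle condition. The results in this direction that we know of are the following:
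\begin{enumerate}
\item \'Etale morphisms of affinoid perfectoid spaces admit Noetherian approximation \cite[\S\S6--7]{Sch12}; see \cite{Ru} for sousperfectoid spaces. Results of this kind describe $f$ locally on $X$, but not the gluing.
\item If $X$ is an algebraic family of projective varieties, one can use the Hilbert scheme.
\item If $S=\Spa(C)$ for a complete algebraically closed extension $C$ of $\Q_p$, then by a theorem of Conrad--Gabber \cite[Corollary 13.16]{BMS}, $X$ is a fibre of a family over some discretely valued subfield of $C$. This is an ingredient in the proof of the degeneration of the Hodge--Tate spectral sequence in \cite{BMS}.
\item If $X=X_0\times S$ is a constant family and $S$ is perfectoid of characteristic $0$, then line bundles on $X$ descend to a rigid base \'etale-locally on $S$ \cite{Heu1}.
\end{enumerate}

\subsection{Approximation of proper families}
Our first result answers the question in general.

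\begin{Theorem}\label{t:intro1}
Let $K$ be a non-archimedean field and let $X\to S$ be a smooth proper morphism of adic spaces over $K$. Then locally on $S$ there are a smooth proper morphism $Y\to T$ of rigid spaces over $K$ and a morphism $S\to T$ such that $X\cong Y\times_TS$.
\end{Theorem}

There is no hypothesis on $S$. In particular, every smooth proper family over a perfectoid space of characteristic $0$ comes locally from rigid geometry over $\Q_p$.

\subsection{A countable list of families}
Neither smoothness nor a ground field is needed, and the families $Y\to T$ can be fixed in advance. We regard $\Z((t))$ as a Tate ring with ring of definition $\Z[[t]]$. It maps to every complete Tate ring once a pseudo-uniformiser is chosen.

\begin{Theorem}\label{t:intro2}
There is a countable set of proper flat morphisms $Y_i\to T_i$, with $T_i$ affinoid of finite type over $\Z((t))$, with the following properties.
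\begin{enumerate}
\item Every proper flat morphism of finite presentation between analytic adic spaces is, locally on the base, a pullback of one of the $Y_i\to T_i$.
\item For every non-archimedean field $K$, the morphism from $\coprod_iT_{i,K}$ to the stack of proper flat families of rigid spaces over $K$ is representable, smooth and surjective.
\end{enumerate}
\end{Theorem}

The notion of flatness over a general base is explained in Definition~\ref{d:family}. The list is indexed by the proper flat morphisms to affine schemes of finite type over $\Z$. Over a field, part 2 shows in particular that proper rigid spaces have convergent versal deformations, as conjectured by Iwanari \cite{Iw}. Our main concern, however, is part 1: the same families also account for all non-Noetherian bases.

\subsection{Applications}
Theorem~\ref{t:intro1} transfers results from rigid to perfectoid bases. For instance, a smooth proper family over a perfectoid space of characteristic $0$ is $v$-locally pulled back from a \emph{smooth} rigid space over $\Q_p$, which is the setting of the relative comparison theorems of \cite{Sch13}.

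Theorem~\ref{t:intro2} also relates different ground fields. For instance, every smooth proper rigid space over $\mathbb C((t))$ lies in an irreducible family together with one over a finite extension of $\Q_p$, for some prime $p$. Precise statements are given in Corollary~\ref{c:main}.

\subsection*{Notation}
Adic spaces are understood in the sense of Huber \cite{Hub}, and all Huber pairs are complete. A non-archimedean field $K$ is complete for a non-trivial valuation of rank one, with no condition on the characteristic or the residue characteristic. A rigid space over $K$ is an adic space locally of finite type over $\Spa(K,\O_K)$. For a point $s$ of an analytic adic space, $(K_s,K_s^+)$ is the completed residue field, where $K_s^+$ may have higher rank. When a ring has a distinguished element $\varpi$, the words ``complete'' and ``torsion-free'' refer to $\varpi$.

\section{Proper families of adic spaces}
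In this section we define the class of morphisms to which our results apply and state the main theorem in its general form. Proofs follow in the later sections.

\subsection{Flatness and formal models}
Let $U=\Spa(R,R^+)$ be an affinoid adic space with $R$ Tate. A \emph{presentation} $(x;e)$ over $U$ consists of finitely many variables $x$ and finitely many elements $e_i\in R\langle x\rangle$. It presents the Huber pair $(D,D^+)$ where $D=R\langle x\rangle/\overline{(e)}$ and $D^+$ is the smallest ring of integral elements containing the images of $R^+$ and $x$.

We call the presentation \emph{flat at} $s\in U$ if the module of relations among the $e_i$ in $K_s\langle x\rangle$ is generated by relations that hold in the ring
\[Q:=\varinjlim_{U'\ni s}\O(U')\langle x\rangle,\]
where $U'$ runs through the rational neighbourhoods of $s$. This says $\operatorname{Tor}_1^Q(Q/(e),K_s\langle x\rangle)=0$, so it depends only on the ideal $(e)\subseteq Q$.

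For a morphism $X\to S$ and such an open $U\subseteq S$, a \emph{chart over $U$} is an affinoid open of $X_U$ together with a presentation of its Huber pair.

\begin{Definition}\label{d:family}
A morphism $f:X\to S$ of analytic adic spaces is \emph{flat of finite presentation at} $s\in S$ if $s$ has an affinoid neighbourhood $U$ such that $X_U$ is quasi-separated and is covered by finitely many charts over $U$ that are flat at $s$. The fibre
\[X_s:=X\times_S\Spa(K_s,K_s^+)\]
then exists and is of finite type over $\Spa(K_s,K_s^+)$. If it is moreover proper, we say that $f$ is a \emph{proper family at} $s$. We call $f$ a \emph{proper family}, or \emph{proper flat of finite presentation}, if this holds at all points.
\end{Definition}

As usual, $f$ is \emph{smooth} if locally its Huber pairs arise from some $R\langle x\rangle$ by finitely many rational localisations and finite \'etale extensions. Of a smooth proper morphism we only require that it is smooth, quasi-compact and quasi-separated, with proper fibres $X_s$.

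\begin{Definition}
Let $R_0$ be a complete torsion-free ring. A complete $R_0$-algebra $L$ is \emph{admissible} if it is torsion-free and $L/\varpi$ is flat and finitely presented over $R_0/\varpi$. A quasi-compact quasi-separated formal scheme over $R_0$ is \emph{admissible} if it is locally $\Spf L$ for such $L$. It is \emph{proper} if its reduction modulo $\varpi$ is.
\end{Definition}

By the local criterion for flatness, $L/\varpi^n$ is then flat and finitely presented over $R_0/\varpi^n$ for all $n$. Conversely, this condition forces a complete algebra to be torsion-free. Hence admissibility is preserved by completed base change to complete torsion-free rings.

Suppose that $R_0\subseteq R^+$ is a ring of definition containing a pseudo-uniformiser $\varpi$. The \emph{generic fibre} $\fX_\eta$ over $U$ of an admissible formal scheme $\fX$ is the functor which sends an adic space $W$ over $U$ to the set of $R_0$-morphisms $(W,\O_W^+)\to\fX$. If it is represented by $X$, we call $\fX$ a \emph{model} of $X$ and write $\spc:X\to\fX$ for the specialisation map.

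\begin{Lemma}\label{l:examples}
The following morphisms are flat of finite presentation at every point:
\begin{enumerate}
\item smooth morphisms that are quasi-compact and quasi-separated;
\item morphisms that have an admissible model locally on the base.
\end{enumerate}
\end{Lemma}

By the flattening theorem \cite[Theorem 5.2]{BL}, the second class contains all proper flat morphisms of rigid spaces.

\subsection{The Approximation Theorem}
We will also descend morphisms to a fixed target. Let $A$ be a Noetherian ring that is complete and torsion-free for some $\varpi\in A$. Let $T_0$ be the adic spectrum of $A\iv$ with respect to the integral closure of $A$. Let $\fZ$ be an admissible formal scheme over $A$ with generic fibre $Z\to T_0$. The \emph{absolute case} is
\[A=\Z[[t]],\qquad \varpi=t,\qquad \fZ=\Spf A.\]

For an $A$-algebra $C$ in which $\varpi$ is nilpotent, let $\M(C)$ be the groupoid of proper flat $C$-schemes of finite presentation equipped with an $A$-morphism to $\fZ$.

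\begin{Theorem}[Approximation Theorem]\label{t:main}
To each pair $(B,y_1)$, where $B$ is a finitely generated $A/\varpi$-algebra and $y_1\in\M(B)$, one can attach an affinoid $T$ of finite type over $T_0$, a proper family $Y\to T$ and a $T_0$-morphism $Y\to Z$, such that the following hold.
\begin{enumerate}
\item Let $f:X\to S$ and $\psi:X\to Z$ be morphisms of adic spaces over $T_0$, and let $f$ be a proper family at $s\in S$. Then there are an open neighbourhood $U$ of $s$, a pair $(B,y_1)$, a $T_0$-morphism $U\to T$ and an isomorphism $X_U\cong Y\times_TU$ over $U$ and $Z$.
\item If in part 1 the fibre $X_s$ is smooth, then $Y\to T$ is smooth over a neighbourhood of the image of $s$.
\item Consider the absolute case. Let $K$ be a non-archimedean field over $\Z((t))$, let $R'\to R$ be a surjection of finite local $K$-algebras, and let $X'$ be a proper flat rigid space over $R'$. Then any $T_0$-morphism $\tau:\Spa(R,R^\circ)\to T$ together with an isomorphism $\tau^*Y\cong X'_R$ lifts to $R'$.
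\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{c:main}\leavevmode
\begin{enumerate}
\item Let $X\to S$ be smooth proper with $S$ perfectoid over $\Q_p$. Then $v$-locally on $S$, it is the pullback of a smooth proper morphism of smooth rigid spaces over $\Q_p$.
\item Let $f:X\to S$ be smooth proper with $S$ sousperfectoid over a perfectoid extension of $\Q_p$. Then all $R^if_*\Omega^j_{X/S}$ are vector bundles.
\item Let $X$ be a proper rigid space over a non-archimedean field $C$. Then $X$ is a fibre of a proper family over an integral domain $D\subseteq C$ that is topologically of finite type over $\Z((t))$. The family can be chosen smooth if $X$ is smooth. It has a fibre defined over a locally compact field of the same characteristic as $C$. Moreover, $X$ is defined over the completion of a finitely generated subfield of $C$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
Properness cannot be omitted from Theorem~\ref{t:main}. Let $C$ be a non-archimedean field and suppose that $a_0,a_1,\ldots\in\O_C$ have algebraically independent residues. Then the morphism from the unit disc to the unit bidisc given by $x\mapsto(x,\sum a_n\varpi^nx^n)$ is not defined over the completion of a finitely generated field, because the residue field of such a field has finite transcendence degree.
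\end{Remark}

\begin{Remark}
Our statements are local for the analytic topology of $S$. We do not claim that one can take $U=S$ when $S$ is affinoid.
\end{Remark}

\subsection{Outline of the proof}
The proof combines two independent results. The first produces a model whose reduction modulo $\varpi$ is accessible to algebraic limit arguments.

\begin{Proposition}\label{p:model}
In the situation of Theorem~\ref{t:main}.1, there are an affinoid neighbourhood $U$ of $s$, a ring of definition $R_0\subseteq\O^+(U)$ containing the image of $A$, and a proper admissible model $\fX$ of $X_U$ over $R_0$, such that $\psi$ extends to $\fX\to\fZ$.
\end{Proposition}

Formal models exist in great generality \cite{Di}, but we need them to be flat and finitely presented. For rigid spaces this is the flattening theorem of Bosch--L\"utkebohmert. We instead start from a model over the valuation ring $K_s^+$, where flatness is automatic, as in the valuative approach to flattening (see \cite{FK}). We then spread out its equations together with their relations.

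The reduction $\fX/\varpi$ descends to some pair $(B,y_1)$. The second result says that finitely many further parameters account for all higher orders. For a complete $A$-algebra $R$, we set $\M(R):=\varprojlim_n\M(R/\varpi^n)$.

\begin{Proposition}\label{p:hull}
For each $(B,y_1)$ there are a Noetherian $A$-algebra $\Lambda$, adically complete for an ideal $J$ with $\Lambda/J=B$, and a lift $y\in\varprojlim_n\M(\Lambda/J^n)$ of $y_1$, with the following property.

Let $R'\to R$ be a surjection of complete $A$-algebras such that $R'/\varpi\to R/\varpi$ has nilpotent kernel, and let $x'\in\M(R')$. Then any continuous $A$-algebra map $u:\Lambda\to R$ together with an isomorphism $u_*y\cong x'_R$ lifts to $R'$.
\end{Proposition}

Using a versal deformation of the special fibre is the idea of Conrad--Gabber, who work over an Artinian ring \cite[Proposition 13.15]{BMS}. For us, $B$ can have any dimension. Hulls along non-Artinian bases go back to Flenner \cite{Fl}, and a general version in spectral algebraic geometry is in \cite[\S18.2.5]{Lur}. We give a direct proof of the form we need, using coherent functors as in \cite{Hall}. The division into a limit argument modulo $\varpi$ and a finiteness statement coming from properness is also used for line bundles in \cite{Heu1}.

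\section{Flat formal models}
In this section we prove Lemma~\ref{l:examples} and Proposition~\ref{p:model}. We use several times the following consequence of \cite[IV, 11.2.6]{EGA}:

\begin{enumerate}[label=$(\ast)$]
\item If $C[x]/(g_1,\dots,g_m)$ is flat over a ring $C$, then the module of relations among the $g_i$ is finitely generated, and its formation commutes with any base change in $C$.
\end{enumerate}

\noindent Indeed, flatness gives the base change property, and the situation descends to a Noetherian subring of $C$ over which it is still flat.

\subsection{Flat charts}

\begin{Lemma}\label{l:extend}
Let $(x;e)$ be a presentation of $D$ that is flat at $s$. Let $h_1,\dots,h_n$ be elements of $R\langle x\rangle[z_1,\dots,z_n]$ such that $\det(\partial h_i/\partial z_j)$ is invertible in $D[z]/(h)$. Then $(x,z;e,h)$ is flat at $s$.

This applies to the presentation of a rational localisation, given by $h_i=g_0z_i-g_i$ for elements $g_0,\dots,g_n$ that generate the unit ideal of $D$.
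\end{Lemma}
\begin{proof}
Let $D_s=K_s\langle x\rangle/(e)$. By the Jacobian condition, $h$ is a regular sequence at every prime of $D_s[z]$ containing it. Since $D_s\langle z\rangle$ is flat over $D_s[z]$, all relations among the $h_j$ in $D_s\langle z\rangle$ are combinations of Koszul relations.

Now let $\sum a_ie_i+\sum b_jh_j=0$ in $K_s\langle x,z\rangle$. After subtracting Koszul relations among the $h_j$, all $b_j$ lie in $(e)$. After subtracting Koszul relations between the $e_i$ and the $h_j$, all $b_j$ vanish. What remains is a combination of relations among the $e_i$ in $K_s\langle x\rangle$, because $K_s\langle x,z\rangle$ is flat over this ring. The claim follows as $(x;e)$ is flat at $s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:examples}]
A presentation without equations is flat. A finite \'etale $D$-algebra has the form $D[z_1,\dots,z_n]/(h_1,\dots,h_n)$ with invertible Jacobian \cite[00U9]{Stacks}. If we rescale the $z_i$ so that they are topologically nilpotent, it is presented by $(x,z;e,h)$. Thus part 1 follows from Lemma~\ref{l:extend}.

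For part 2, let $L$ be admissible over $R_0$ and choose a surjection $P=R_0\langle x\rangle\to L$. By $(\ast)$, there is an exact sequence $(P/\varpi)^l\to(P/\varpi)^m\to P/\varpi\to L/\varpi\to0$, and it stays exact after any base change. Since $P$ and $L$ are complete and torsion-free, it lifts to an exact sequence $P^l\to P^m\to P\to L\to0$. By Lemma~\ref{l:complete}, the complex $P^l\to P^m\to P$ stays exact over $K_s^+\langle x\rangle$. Inverting $\varpi$ gives flatness at $s$.
\end{proof}

\subsection{Spreading out from a valuation ring}
Let $f:X\to S$ be flat of finite presentation at $s$. We may assume that $S$ is affinoid with pseudo-uniformiser $\varpi$. Put $V:=K_s^+$.

A \emph{stage} is a pair $(U,R_0)$ where $U$ is a rational neighbourhood of $s$ and $R_0\subseteq\O^+(U)$ is a ring of definition containing $\varpi$. The stages form a filtered system under shrinking $U$ and enlarging $R_0$. We say that a statement holds \emph{eventually} if it holds from some stage on. The colimit of the rings $R_0$ is $\O^+_{S,s}$. The functions in this ring that vanish at $s$ form a $\varpi$-divisible ideal, so
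\begin{equation}\label{eq:colim}
\varinjlim R_0/\varpi^n=V/\varpi^n\qquad\text{for all }n.
\end{equation}

We use the following facts from Raynaud's theory over $V$. In arbitrary rank, they can be found in \cite[0.9.2, II.3.1 and II.A.5]{FK}.
\begin{enumerate}[label=(R\arabic*)]
\item A submodule of $V\langle x\rangle^m$ with torsion-free quotient is finitely generated. In particular, torsion-free quotient rings of $V\langle x\rangle$ are admissible.
\item The specialisation map of an admissible formal scheme over $V$ is surjective and closed.
\item If a quasi-separated adic space over $\Spa(K_s,V)$ has a finite open cover by generic fibres of affine admissible formal schemes, then it has an admissible model with an open cover by blow-ups of these in finitely generated open ideals.
\end{enumerate}

\begin{Definition}
Let $W$ be a chart with presentation $(x;e)$. Its \emph{lattice} $L(W)$ at the stage $(U,R_0)$ is the image of $R_0\langle x\rangle$ in $\O(W_U)$. Its \emph{lattice at} $s$ is the image $L_s(W)$ of $V\langle x\rangle$ in $\O(W_s)$.
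\end{Definition}

\begin{Lemma}\label{l:lattice}
If $W$ is flat at $s$, then eventually $L(W)$ is admissible. From then on, its completed base change to a later stage is the lattice at that stage, and $L(W)\hotimes_{R_0}V=L_s(W)$.
\end{Lemma}
\begin{proof}
Write $P=R_0\langle x\rangle$, $P_\infty=\varinjlim P$ and $P_s=V\langle x\rangle$. By \eqref{eq:colim} we have $P_\infty/\varpi^n=P_s/\varpi^n$. Hence $P_\infty\iv$ has dense image in $P_s\iv$, and the preimage of $P_s$ in $P_\infty\iv$ is $P_\infty$.

Let $N\subseteq P_\infty\iv^m$ be any submodule, let $N_s\subseteq P_s\iv^m$ be the span of its image, and let $N_s^+=N_s\cap P_s^m$. We claim that $N_s^+$ is generated by the images of finitely many elements of $N\cap P_\infty^m$. By (R1), it has a finite set of generators. Write each of them as a linear combination of images of elements of $N$, and approximate the coefficients by elements of $P_\infty\iv$. This changes the generators by elements of $N_s\cap\varpi P_s^m=\varpi N_s^+$, so they still generate by Nakayama's Lemma. The resulting elements of $N$ map into $P_s^m$, so they lie in $P_\infty^m$. This proves the claim.

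Applying the claim to the ideal $(e)$, we find $g_1,\dots,g_m\in(e)\cap P_\infty$ with $L_s(W)=P_s/(g)$. After adding the $\varpi^Ne_i$ for $N\gg0$, we may assume $(g)=(e)$ in $P_\infty\iv$. Now apply the claim to the module $N$ of relations among the $g_i$. Since $W$ is flat at $s$, the module $N_s$ consists of all relations in $P_s\iv$. We thus eventually have a complex
\begin{equation}\label{eq:complex}
P^l\longrightarrow P^m\xrightarrow{\ g\ }P
\end{equation}
whose base change to $P_s$ is exact in the middle with cokernel $L_s(W)$.

As $L_s(W)$ is flat over $V$, this base change stays exact modulo $\varpi$. By \eqref{eq:colim} and \cite[IV, 11.2.6]{EGA}, the ring $P/(\varpi,g)$ is eventually flat over $R_0/\varpi$. By $(\ast)$, the middle homology of \eqref{eq:complex} modulo $\varpi$ is then a finitely generated module that commutes with base change. It vanishes in the colimit, hence it vanishes eventually. Lemma~\ref{l:complete} now shows that $P/(g)$ is complete and torsion-free. It is therefore admissible, and it equals $L(W)$.

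Finally, a completed base change of $P/(g)$ to a complete torsion-free ring $R_0'$ is a torsion-free quotient of $R_0'\langle x\rangle$, and after inverting $\varpi$ it becomes the ring presented by $(x;e)$. So it is the image of $R_0'\langle x\rangle$ in that ring.
\end{proof}

\begin{Lemma}\label{l:glue}
Let $W_1,\dots,W_r$ be charts that are flat at $s$. Suppose that the $\Spf L_s(W_j)$ form an open cover of an admissible model $\fX_s$ of $X_s$, inducing the cover of $X_s$ by the $W_{j,s}$. Then eventually the $\fW_j:=\Spf L(W_j)$ glue to an admissible model $\fX$ of $X_U$ with $\fX\hotimes_{R_0}V=\fX_s$. If $X_s$ is proper, then eventually $\fX$ is proper.
\end{Lemma}
\begin{proof}
By Lemma~\ref{l:lattice}, \eqref{eq:colim} and \cite[IV, \S8]{EGA}, the schemes $\fW_j/\varpi$ eventually glue to a scheme $X_1$ of finite presentation over $R_0/\varpi$ whose base change to $V/\varpi$ is $\fX_s/\varpi$. Cover each overlap in $X_1$ by finitely many opens that are principal in both pieces, say $D(h)=D(h')$ with $h\in L(W_j)$ and $h'\in L(W_k)$. We write $W_j$ also for its restriction to $U$. We claim that eventually:
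\begin{enumerate}[(a)]
\item The $W_j$ cover $X_U$. For each pair $(h,h')$ we have $W_j(|h|=1)=W_k(|h'|=1)$, and these sets cover $W_j\cap W_k$.
\item The subrings $L:=L(W_j)\langle1/h\rangle$ and $L':=L(W_k)\langle1/h'\rangle$ of the ring of functions on this set are equal.
\item Modulo $\varpi$, the equality in (b) is the gluing isomorphism of $X_1$.
\end{enumerate}

Each statement holds over $V$ by assumption. Part (a) consists of finitely many equalities between quasi-compact opens in the spectral space $X_U$. They hold on the image of $X_s$, which is $\bigcap_UX_U$. By compactness of the constructible topology, they hold eventually.

For (b), we have $L\iv=L'\iv$ by (a). Let $c$ be one of finitely many topological generators of $L$ over $R_0$, and choose $n$ with $\varpi^nc\in L'$. The class of $\varpi^nc$ in $L'/\varpi^n$ vanishes after base change to $V/\varpi^n$, so by \eqref{eq:colim} it vanishes eventually. Then $c\in L'$. As $L'$ is closed, we get $L\subseteq L'$, and by symmetry $L=L'$.

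Part (c) is an equality between two maps of finitely presented $R_0/\varpi$-algebras, so it too follows from \eqref{eq:colim}.

The specialisation maps of the $\fW_j$ now glue to a continuous map $\spc:X_U\to X_1$ with $\spc^{-1}(\fW_j)=W_j$. The structure sheaves of the $\fW_j$ are torsion-free, so they are subsheaves of $\spc_*\O_X$. They agree on overlaps by (b) and (c). Hence they glue to the desired model $\fX$.

Suppose that $X_s$ is proper. By (R2), the image of the diagonal of $\fX_s$ is the specialisation of the diagonal of $X_s$, so it is closed. Similarly, let $F$ be a closed subset of $\fX_s\times\mathbb A^n$. Its image in $\mathbb A^n_{V/\varpi}$ is the specialisation of the image of $\spc^{-1}(F)$ in the polydisc, so it is closed. Thus $\fX_s/\varpi$ is separated and universally closed \cite[05JX]{Stacks}. By \cite[IV, 8.10.5]{EGA}, $X_1$ is eventually proper.
\end{proof}

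\begin{proof}[Proof of Proposition~\ref{p:model}]
Eventually $R_0$ contains the image of $A$. Start with a finite cover of $X_U$ by charts that are flat at $s$. By Lemma~\ref{l:extend}, we may replace these by rational localisations, and so assume that $\psi$ maps each chart into the generic fibre of an affine open $\Spf H\subseteq\fZ$. By the same lemma with $g_0=1$, we may add the pullbacks of finitely many topological generators of $H$ to the variables of the chart. Then $H$ maps to the lattice of this chart and of all its rational localisations.

Apply (R3) to the lattices at $s$ of these charts. By \eqref{eq:colim}, each of the ideals that are blown up is generated by a power of $\varpi$ and finitely many elements defined at some stage. The standard affine opens of the blow-up for these generators are given by the lattices at $s$ of the corresponding rational localisations $W_j$. These are flat at $s$ by Lemma~\ref{l:extend}. So Lemma~\ref{l:glue} gives a proper admissible model $\fX$.

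By construction, $\psi$ extends to morphisms $\psi_j:\fW_j\to\fZ$. They agree on overlaps after base change to $V$, because there $\spc$ is surjective and functions embed into the generic fibre. By \eqref{eq:colim}, they eventually agree on overlaps modulo $\varpi$, hence as maps of topological spaces. They then agree on functions, since $\O_\fX\subseteq\spc_*\O_X$.
\end{proof}

\section{Noetherian hulls}
The aim of this section is to prove Proposition~\ref{p:hull}. We fix $(B,y_1)$. The basic property of $\M$ is the strong Rim--Schlessinger condition: if $C'\to C$ is surjective with nilpotent kernel and $C''\to C$ is arbitrary, then
\begin{equation}\label{eq:RS}
\M(C'\times_CC'')=\M(C')\times_{\M(C)}\M(C'').
\end{equation}
The inverse functor is given by the pushout of schemes along a thickening, see \cite[Section 07RS]{Stacks} or \cite[Appendix A]{Hall}.

\subsection{Thickenings and extensions}
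\begin{Definition}
A \emph{thickening} $\xi=(C,y)$ consists of a surjection of $A$-algebras $C\to B$ with nilpotent kernel $J_\xi$, an object $y\in\M(C)$, and an isomorphism $y_B\cong y_1$. It is \emph{of finite type} if $C$ is a finitely generated $A$-algebra. A morphism $(C',y')\to(C,y)$ is an $A$-algebra map $C'\to C$ over $B$ together with an isomorphism $y'_C\cong y$ inducing the identity of $y_1$.

An \emph{extension} of $\xi$ by a $B$-module $M$ is a morphism $\xi'\to\xi$ that is surjective on rings, whose kernel is killed by $J_{\xi'}$ and is identified with $M$. It is \emph{versal} if it maps over $\xi$ to every extension of $\xi$.
\end{Definition}

The final object is $\xi_1:=(B,y_1)$. By \eqref{eq:RS}, fibre products along surjections exist and are computed on rings. We write $B[M]$ for the trivial extension of $\xi_1$ by $M$. This is a group object, and any extension by $M$ is a torsor under it: $\xi'\times_\xi\xi'=\xi'\times B[M]$. Define functors on $B$-modules by
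\[D(\xi,M):=\Hom(\xi,B[M]),\qquad E(\xi,M):=\{\text{extensions of $\xi$ by $M$}\}/\cong,\]
where $E$ is functorial by pushout. By \eqref{eq:RS}, both preserve finite products in $M$, so they are $B$-linear. Also by \eqref{eq:RS}, $D(\xi,-)$ is left exact.

For an extension $\xi'\to\xi$ by $N$, there is an exact sequence
\begin{equation}\label{eq:four}
0\to D(\xi,M)\to D(\xi',M)\to\Hom_B(N,M)\to E(\xi,M),
\end{equation}
whose last two maps are restriction to $N$ and pushout of $\xi'$. Indeed, a morphism out of $\xi'$ factors through $\xi$ if and only if it kills $N$. A trivialisation of the pushout along $\phi:N\to M$ is the same as a morphism $\xi'\to B[M]$ that restricts to $\phi$.

\begin{Lemma}\label{l:coherent}
Let $\xi$ be of finite type. Then $D(\xi,-)=\Hom_B(\Omega(\xi),-)$ for a finite $B$-module $\Omega(\xi)$, and $\xi$ has a versal extension by a finite $B$-module.
\end{Lemma}
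\begin{proof}
Let $\xi=(C,y)$, where $y$ is given by a morphism of $C$-schemes $Y\to\fZ_C$. Put
\[\mathcal T^i(M):=\Ext^i_Y(L_{Y/\fZ_C},M\otimes_C\O_Y).\]
Since $\fZ$ is flat over $A$, the deformation theory of \cite[III.2.1]{Ill} applies as follows. The obstruction to lifting $y$ along a ring extension of $C$ by $M$ lies in $\mathcal T^2(M)$ and is natural in $M$. If it vanishes, the isomorphism classes of lifts form a torsor under $\mathcal T^1(M)$, and each lift has automorphism group $\mathcal T^0(M)$. The automorphisms of the ring extension are the derivations $C\to M$. This gives an exact sequence of functors
\[0\to\mathcal T^0\to D(\xi,-)\to\operatorname{Der}_A(C,-)\to\mathcal T^1\to E(\xi,-)\to\operatorname{Exal}_A(C,-)\to\mathcal T^2.\]

The ring $C$ is Noetherian, $Y$ is proper and flat over it, and the cotangent complex has coherent cohomology. By \cite[08IF]{Stacks}, there is thus a perfect complex $\mathcal K$ of $C$-modules with $\mathcal T^i(M)=H^i(\mathcal K\otimes^L_CM)$ for $i\le2$. Hence these functors are coherent in the sense of the appendix. The functors $\operatorname{Der}$ and $\operatorname{Exal}$ are computed by a resolution of $L_{C/A}$ by finite free modules, so they are coherent as well.

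By Lemma~\ref{l:functors}, it follows that $D(\xi,-)$ and $E(\xi,-)$ are coherent, and that the former is represented by a finite module. A surjection $\Hom_B(N,-)\to E(\xi,-)$ with $N$ finite corresponds to a versal extension by $N$.
\end{proof}

\subsection{Construction of the hull}
An arbitrary tower of versal extensions may acquire new generators at every step, and then its limit need not be Noetherian. We prevent this by making $\Omega$ free at the first step and constant afterwards.

\begin{proof}[Proof of Proposition~\ref{p:hull}]
We construct thickenings $\xi_n=(\Lambda_n,y_n)$ of finite type, each a versal extension of the previous one.

\begin{step}
\emph{There is a versal extension $\xi_2\to\xi_1$ by a finite module such that $\Omega(\xi_2)$ is free.}

Let $\xi'\to\xi_1$ be a versal extension by a finite module, and put $\Omega=\Omega(\xi')$. Choose an exact sequence $0\to N\to F\to\Omega\to0$ with $F$ finite free. Using the universal morphism $\xi'\to B[\Omega]$, set
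\[\xi_2:=\xi'\times_{B[\Omega]}B[F].\]
This is an extension of $\xi_1$ by a finite module, and it is versal because it maps to $\xi'$. It is also an extension of $\xi'$ by $N$. The projection to $B[F]$ defines a map $\Hom_B(F,M)\to D(\xi_2,M)$, which extends to a map from
\[0\to\Hom_B(\Omega,M)\to\Hom_B(F,M)\to\Hom_B(N,M)\]
to the first three terms of \eqref{eq:four} for $\xi_2\to\xi'$. On the outer terms this is an isomorphism. If $M$ is injective, the displayed sequence is right exact, so the middle map is bijective. As both functors are left exact, it is bijective for all $M$. Thus $\Omega(\xi_2)=F$.
\end{step}

\begin{step}
\emph{If $\Omega(\xi_n)$ is free, there is a versal extension $\xi_{n+1}\to\xi_n$ by a finite module such that $D(\xi_n,-)\to D(\xi_{n+1},-)$ is an isomorphism.}

Let $\xi'\to\xi_n$ be a versal extension by a finite module $N'$. By \eqref{eq:four}, the sequence
\[N'\to\Omega(\xi')\to\Omega(\xi_n)\to0\]
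is exact. Let $N$ and $G$ be the kernel and the image of the first map. As $\Omega(\xi_n)$ is free, there is a retraction $\Omega(\xi')\to G$. It corresponds to a morphism $\xi'\to B[G]$ that maps $N'$ onto $G$. Therefore
\[\xi_{n+1}:=\xi'\times_{B[G]}\xi_1\]
is an extension of $\xi_n$ by $N$. It maps to $\xi'$, so it is versal, and $\xi'$ is its pushout along $N\subseteq N'$.

By \eqref{eq:four}, it remains to show that $\Hom_B(N,M)\to E(\xi_n,M)$ is injective. Let $\phi$ be in the kernel. After enlarging $M$ to an injective module, $\phi$ extends to $\phi':N'\to M$. The pushout of $\xi'$ along $\phi'$ is the pushout of $\xi_{n+1}$ along $\phi$, so it is trivial. By \eqref{eq:four}, $\phi'$ factors through $N'\to\Omega(\xi')$. Hence $\phi=0$.
\end{step}

We have now constructed the tower $(\xi_n)$. By pulling back extensions, versality gives:
\begin{enumerate}[label=(L)]
\item For any extension $\eta'\to\eta$, every morphism $\xi_n\to\eta$ lifts to a morphism $\xi_{n+1}\to\eta'$.
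\end{enumerate}

\begin{step}
\emph{For $m\ge n$, we have $\Lambda_m/J_{\xi_m}^n=\Lambda_n$.}

Let $\eta$ be the quotient of $\xi_m$ by $J_{\xi_m}^n$. Since $J_{\xi_n}^n=0$, there is a surjection $\pi:\eta\to\xi_n$. We need to show that it is an isomorphism. This is clear for $n=1$.

Let $n=2$. Then $\eta$ is an extension of $\xi_1$, so by (L) the set $\Hom(\xi_2,\eta)$ is non-empty. It is a torsor under $D(\xi_2,J_\eta)=\Hom_B(F,J_\eta)$. Likewise, $\Hom(\xi_2,\xi_2)$ is a torsor under $\Hom_B(F,J_{\xi_2})$. As $F$ is free, the first group surjects onto the second. Hence $\pi$ has a section, and so it is a trivial extension by its kernel $M$. By \eqref{eq:four}, the identity of $M$ extends to an element of $D(\eta,M)$. But the inclusions
\[D(\xi_2,M)\subseteq D(\eta,M)\subseteq D(\xi_m,M)\]
are equalities by Step 2, so this element kills $M$. Thus $M=0$.

Let $n>2$. By the previous case, the quotient of $\eta$ by $J_\eta^2$ is $\xi_2$. Applying (L) along the $J_\eta$-adic filtration, we get a morphism $\sigma:\xi_n\to\eta$ over $\xi_2$. It is surjective on rings, since it is so modulo $J_\eta^2$. Then $\pi\sigma$ is a surjective endomorphism of the Noetherian ring $\Lambda_n$, hence bijective. So $\sigma$ and $\pi$ are isomorphisms.
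\end{step}

Put $\Lambda=\varprojlim\Lambda_n$, $J=\ker(\Lambda\to B)$ and $y=(y_n)$. By Step 3 and \cite[$0_{\mathrm I}$, 7.2.7--7.2.8]{EGA}, the ring $\Lambda$ is Noetherian and $J$-adically complete, and $\Lambda/J^n=\Lambda_n$.

\begin{step}
\emph{The lifting property holds.}

Suppose first that $\varpi$ is nilpotent in $R'$, so that $R'\to R$ has nilpotent kernel $I$. Then $u$ factors through some $\Lambda_n$. By \eqref{eq:RS}, the objects $y_n$ and $x'$ glue to a thickening $\eta$ with ring $\Lambda_n\times_RR'$. The filtration of $I$ by the ideals $J_\eta^iI$ factors $\eta\to\xi_n$ into finitely many extensions. By (L), there is a morphism $\xi_m\to\eta$ over $\xi_n$ for some $m$. Projecting to $R'$ gives the required lift.

In general, apply this case successively for $n=0,1,2,\dots$ to the surjections
\[R'/\varpi^{n+1}\to R'/\varpi^n\times_{R/\varpi^n}R/\varpi^{n+1},\]
which have nilpotent kernel. By \eqref{eq:RS}, the lift over $R'/\varpi^n$ and the given data over $R/\varpi^{n+1}$ combine to data over the target. We conclude by passing to the limit.\qedhere
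\end{step}
\end{proof}

\section{Proof of the main theorem}
Given $(B,y_1)$, let $(\Lambda,J,y)$ be as in Proposition~\ref{p:hull}. Let $\Lambda'$ be the $\varpi$-adic completion of the subring $\Lambda[J/\varpi]\subseteq\Lambda\iv$. It is Noetherian and torsion-free, and $J\Lambda'=\varpi\Lambda'$. The ring $\Lambda'/\varpi$ is finitely generated over $B$, so $\Lambda'$ is topologically of finite type over $A$.

The base change of $y$ is a proper admissible formal scheme $\fY$ over $\Lambda'$ with a morphism to $\fZ$. We define
\[(Y\to T):=\text{the generic fibre of }\fY\to\Spf\Lambda'.\]
These are adic spaces because the rings of definition are Noetherian. The morphism is proper by \cite[Remark 1.3.18]{Hub}, and flat of finite presentation by Lemma~\ref{l:examples}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
1. Let $\fX\in\M(R_0)$ be the model from Proposition~\ref{p:model}. By \cite[IV, 8.8.2, 8.10.5, 11.2.6]{EGA}, its reduction is the base change of some pair $(B,y_1)$ along a map $B\to R_0/\varpi$. Apply Proposition~\ref{p:hull} to the surjection $R_0\to R_0/\varpi$ and the map $\Lambda\to B\to R_0/\varpi$. We obtain $u:\Lambda\to R_0$ with $u(J)\subseteq\varpi R_0$ and $u_*y\cong\fX$.

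As $R_0$ is complete and torsion-free, $u$ extends to $\Lambda'$. It thus defines a morphism $U\to T$, and $\fX\cong\fY\hotimes_{\Lambda'}R_0$ over $\fZ$. By the functorial definition of the generic fibre, $X_U$ represents $Y\times_TU$.

\medskip

2. Let $\tau\in T$ be the image of $s$, and let $w\in Y$ be a point over $\tau$. It is the image of a point of $X_s$. Choose a chart at $w$ as in the proof of Lemma~\ref{l:examples}.2, with ideal $I\subseteq\O(T)\langle x_1,\dots,x_n\rangle$. By the Jacobian criterion, $Y\to T$ is smooth near $w$ if and only if
\[d:I\otimes K_w\to K_w^n\]
is injective. The same proof shows that the base change of $I$ to $K_s\langle x\rangle$ is the ideal of the corresponding chart of $X_s$. Hence the condition follows from the smoothness of $X_s$. The non-smooth locus of $Y\to T$ is therefore a closed set whose image does not contain $\tau$. This image is closed by properness.

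\medskip

3. Let $S=\Spa(R',R'^\circ)$, with its unique point $s$, and let $X=X'_R$. We consider rings of definition $R_0'\subseteq R'$ containing $\O_K$, and denote by $R_0$ their images in $R$. An element of $R'$ is power-bounded if and only if its image in $R$ is. As $\Lambda'$ is topologically finitely generated, $\tau$ is therefore eventually given by a map $\Lambda'\to R_0$. Then $\fX:=\fY\hotimes_{\Lambda'}R_0$ is a model of $X$.

Choose a finite affine cover of $\fX$ by opens $\Spf L_j$ with generic fibres $W_j$. The corresponding opens $W_j'\subseteq X'$ are nilpotent thickenings of affinoids, so they are affinoid. By lifting topological generators of $L_j$, we make them into charts. These are flat at $s$, because $\O(W_j')$ is flat over $R'$ and $K_s\langle x\rangle=R'\langle x\rangle\otimes_{R'}K_s$. Their lattices at $s$ are the $L_j\hotimes_{R_0}V$, which glue to $\fX\hotimes_{R_0}V$. By Lemma~\ref{l:glue}, we eventually get a proper admissible model $\fX'$ of $X'$ over $R_0'$.

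We claim that $\fX'\hotimes_{R_0'}R_0=\fX$. Both are models of $X$. By the last paragraph of the proof of Lemma~\ref{l:lattice}, both are covered by the formal spectra of the images of $R_0\langle x\rangle$ in the $\O(W_j)$. The map $R_0\to V$ is integral with nilpotent kernel, so by (R2) both specialisation maps are surjective. The overlaps and the transition maps are thus determined by the generic fibre, which proves the claim.

By Proposition~\ref{p:hull}, the map $\Lambda\to R_0$ lifts to $u':\Lambda\to R_0'$, together with a compatible isomorphism $u'_*y\cong\fX'$. The elements of $u'(J)/\varpi$ are power-bounded, since their images in $R$ are. Hence $u'$ extends to $\Lambda'$ after enlarging $R_0'$, and this gives the desired lift of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:intro1} and~\ref{t:intro2}]
Consider the absolute case. There are only countably many isomorphism classes of pairs $(B,y_1)$, and we let $Y_i\to T_i$ be the associated families. Any analytic adic space maps locally to $T_0$, so Theorem~\ref{t:intro2}.1 follows from Theorem~\ref{t:main}.1.

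For a non-archimedean field $K$, send $t$ to a pseudo-uniformiser. The base change $Y_{i,K}\to T_{i,K}$ is then a proper flat morphism of rigid spaces over $K$. Thus Theorem~\ref{t:intro1} follows from Lemma~\ref{l:examples}.1 and parts 1 and 2 of Theorem~\ref{t:main}.

For Theorem~\ref{t:intro2}.2, we use that the functor of morphisms between two proper flat families of rigid spaces is representable by a rigid space. This is due to Conrad--Gabber; see \cite[\S1 and Theorem 1.1]{PY}. The functor of isomorphisms is a fibre product of such functors, so it is representable too.

Now let $X\to S$ be a proper flat morphism of rigid spaces. The fibre product of $S$ and $T_{i,K}$ over the stack is the space of isomorphisms between the pullbacks of $X$ and $Y_{i,K}$ to $S\times T_{i,K}$. By Theorem~\ref{t:main}.3, its projection to $S$ satisfies the infinitesimal lifting criterion for finite local $K$-algebras, so it is smooth. By Theorem~\ref{t:main}.1, the union over all $i$ has sections locally on $S$.
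\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
1. By Theorem~\ref{t:intro1}, we may assume that $X$ is pulled back from a smooth proper family over an affinoid rigid space $T$ over $\Q_p$. Resolution of singularities for the excellent scheme $\Spec\O(T)_{\mathrm{red}}$ \cite{Tem} gives a proper surjection $\widetilde T\to T$ with $\widetilde T$ smooth. The diamond $S\times_T\widetilde T$ is quasi-compact and surjective over $S$, hence a $v$-cover \cite[Lemma 12.11]{Sch17}. Any perfectoid $v$-cover of this diamond has the desired property.

2. By Theorem~\ref{t:intro1}, we may assume that $X$ is pulled back from a rigid space $T$ over the given perfectoid field. As $S$ is reduced, we may take $T$ to be reduced. By \cite[\S1.1 and \S1.5]{Heu2}, the Hodge cohomology sheaves of a smooth proper morphism to such a $T$ are vector bundles, and they commute with base change to sousperfectoid spaces.

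3. By Theorem~\ref{t:intro2}, $X$ is pulled back from an affinoid $T$ of finite type over $\Z((t))$. If $X$ is smooth, we shrink $T$ so that the family is smooth. Let $D$ be the image of $\O(T)$ in $C$, with the quotient topology. Then $X$ is defined over the closure in $C$ of the fraction field of $D$. This is the closure of the field generated by $t$ and finitely many topological generators of $D$.

Let $D_0\subseteq D$ be a ring of definition, topologically of finite type over $\Z[[t]]$, whose integral closure is $D^+$. A maximal ideal $\mathfrak m\subseteq D_0$ contains $t$, so its residue field is finite, say of characteristic $p$. Put $a=pt$ if $C$ has characteristic $0$, and $a=t$ otherwise. As $a\ne0$, there is a prime $\mathfrak p\subseteq\mathfrak m$ with $a\notin\mathfrak p$ and $\dim(D_0/\mathfrak p)_{\mathfrak m}=1$.

The domain $D_0/\mathfrak p$ is $t$-adically complete, so $\Spec D_0/(\mathfrak p,t)$ is connected. Since $\mathfrak m$ is an isolated point of it, it is the only point. Thus $D_0/\mathfrak p$ is a complete local domain of dimension one with finite residue field. Its fraction field is locally compact, and it has the same characteristic as $C$ by the choice of $a$.
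\end{proof}

\subsection{Approximation of isomorphisms}
Finally, the auxiliary space $Z$ in Theorem~\ref{t:main} allows us to descend isomorphisms. This shows that two approximations of the same family have a common refinement.

\begin{Corollary}
Let $Y_1\to T_0$ and $Y_2\to T_0$ be smooth proper morphisms of rigid spaces over a discretely valued field $K$. Let $S$ be a sousperfectoid space over $T_0$, and let $\phi:Y_{1,S}\to Y_{2,S}$ be an isomorphism over $S$. Then locally on $S$ there is a factorisation $S\to T\to T_0$ through a rigid space over $K$ such that $\phi$ comes from an isomorphism $Y_{1,T}\to Y_{2,T}$.
\end{Corollary}
\begin{proof}
By \cite[Theorem 5.2]{BL}, we may localise on $T_0$ and assume that it is the generic fibre of $\Spf A$, with $A$ Noetherian, and that $Z=Y_1\times_{T_0}Y_2$ has an admissible model over $A$. Let $s\in S$. Apply Theorem~\ref{t:main} to $X=Y_{1,S}$ and the map $X\to Z$ given by the graph of $\phi$. We get a smooth proper family $Y\to T$ and morphisms $q_i:Y\to Y_{i,T}$, which near $s$ pull back to the identity and to $\phi$ respectively.

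Let $\tau\in T$ be the image of $s$. Each $q_i$ induces an isomorphism on relative differentials along the fibre over $\tau$. By properness, it is therefore \'etale after shrinking $T$ around $\tau$. Being proper, it is then finite \'etale. Its degree is one along the fibre over $\tau$, so it is an isomorphism after shrinking $T$ again. Now $q_2q_1^{-1}$ is the desired isomorphism.
\end{proof}

\appendix
\section{Lemmas on complete modules and coherent functors}

\begin{Lemma}\label{l:complete}
Let $P$ be a complete torsion-free ring, and let $P^l\xrightarrow{h}P^m\xrightarrow{g}P$ be a complex whose reduction modulo $\varpi$ is exact in the middle. Then the complex is exact in the middle, and the cokernel of $g$ is complete and torsion-free.
\end{Lemma}
\begin{proof}
Let $I$ be the image of $g$. If $g(a)\in\varpi P$, then $a=h(b)+\varpi a'$ for some $b$ and $a'$, so $g(a)=\varpi g(a')$. Hence $P/I$ is torsion-free, and $I\cap\varpi^nP=\varpi^nI$ for all $n$. A series in $I$ that converges in $P$ therefore lifts to a convergent series in $P^m$. So $I$ is closed and $P/I$ is complete. If $g(a)=0$, then also $g(a')=0$, and iterating shows that $a$ is in the image of $h$.
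\end{proof}

Let $B$ be a Noetherian ring and write $h^N=\Hom_B(N,-)$. A $B$-linear endofunctor of the category of $B$-modules is \emph{coherent} if it is the cokernel of a map $h^{N'}\to h^N$ with $N$ and $N'$ finite. The following facts are standard, see \cite{Har}.

\begin{Lemma}\label{l:functors}
Coherent functors are stable under kernels, cokernels and extensions. In particular, $M\mapsto H^i(\mathcal K\otimes_BM)$ is coherent for any complex $\mathcal K$ of finite projective modules. A left exact coherent functor is of the form $h^\Omega$ with $\Omega$ finite.
\end{Lemma}
\begin{proof}
By Yoneda's Lemma, the $h^N$ are projective objects. The kernel of a map $h^{N'}\to h^N$ is represented by the cokernel of the corresponding map $N\to N'$. The first statement follows formally from these two facts. The second follows since $\mathcal K^i\otimes_B-$ is represented by the dual of $\mathcal K^i$.

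For the last statement, let $D$ be the cokernel of $h^{N'}\to h^N$ and put $\Omega=\ker(N\to N')$. Restriction defines a map $D\to h^\Omega$, which is bijective on injective modules. If $D$ is left exact, it is thus bijective on all modules.
\end{proof}

\end{document}
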